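# Subquadratic Token Dissemination Over Time-Varying Networks via Gossip with Error Feedback

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the task of delivering $k\le n$ indivisible tokens to all $n$ nodes of a network that stays connected but may change completely in every round. Flooding takes $O(nk)$ rounds. Whether a distributed token-forwarding algorithm can be polynomially faster has been open, even when the graph sequence is fixed in advance by an oblivious adversary. We answer this question for oblivious adversaries with an algorithm that takes $O(nk^{2/3}\log^{8/3}n)$ rounds from any initial placement of the tokens. For all-to-all exchange this is $\tilde O(n^{5/3})$. Each node sends one token and $O(\log n)$ control bits per round. Random sampling makes the tokens interchangeable, which lets us move them by compressed gossip with an error-feedback memory, a mechanism resembling one used in decentralized optimization.

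## 1 Introduction

This paper concerns the *token dissemination* problem. A collection of $k$ tokens is placed arbitrarily on $n$ nodes, and every node must receive every token. An algorithm is *token-forwarding* if it stores, copies and transmits tokens but never splits or combines them.

The case $k=n$ is a universal primitive: once every node has every input, it can evaluate any function of the inputs. Kuhn, Lynch and Oshman [1] made it a central problem in the theory of dynamic networks.

### 1.1 Time-varying Networks

On a fixed network, pipelining solves the problem in $O(n+k)$ rounds. On a changing network the next link of a pipeline may disappear, and the standard solution floods the tokens one at a time. Small diameter does not help. On the star with a rotating center used by Kovalev et al. [2] (see also [3]), every graph has diameter two, yet one flood can take $\Omega(n)$ rounds.

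If the adversary chooses each graph after seeing which tokens are about to be broadcast, $\Omega(nk/\log n)$ rounds are necessary [4]. For weaker adversaries, Dutta et al. [4] and Augustine et al. [5] asked whether a distributed algorithm can break the quadratic barrier. Augustine et al. studied the oblivious adversary and obtained subquadratic bounds with a central coordinator, or on a restricted class of graph sequences.

### 1.2 Contributions

1. **A subquadratic distributed algorithm.** We solve token dissemination in $O(nk^{2/3}\log^{8/3}n)$ rounds on every oblivious sequence of connected graphs (Theorem 2). To our knowledge, this is the first polynomial improvement over flooding that needs no coordinator and no assumption on the placement or on the graphs beyond connectivity.
2. **Error feedback for indivisible data.** The method ADOM+ of [2], following ADOM [6], treats each gossip step as a contractive compression and keeps the uncommunicated remainder in a memory. Its analysis needs one inequality per graph and no relation between consecutive graphs. Our gossip round has a similar structure but moves tokens, which cannot be averaged (Section 3).

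**Table 1.** Round complexity for $k=n$, with tokens of $O(\log n)$ bits.

| Algorithm | Rounds | Distributed | Restrictions |
|---|---|---|---|
| **Known results** | | | |
| Flooding [1] | $O(n^2)$ | yes | none |
| Network coding [7] | $O(n^2/\log n)$ | yes | combines tokens |
| Sym-Diff [4] | $\tilde O(n)$ | yes | each node starts with a random constant fraction of the tokens |
| Rand-Diff [5] | $\tilde O(n^{5/3})$ | yes | oblivious, "paths-respecting" graphs |
| Centralized [5] | $\tilde O(n^{3/2})$ | no | oblivious |
| **Our result** | | | |
| Algorithm 2 | $\tilde O(n^{5/3})$ | yes | oblivious |

**Related Work.** Against oblivious adversaries, Rand-Diff needs $\tilde\Omega(n^{3/2})$ rounds, and a class of knowledge-based algorithms needs $\tilde\Omega(n^{4/3})$ [5]. Random walks give speedups on regular graph sequences that mix quickly [8].

Several of our ingredients have earlier sources. Seeding tokens at random before copying them appears in [4, 5, 8]. The centralized algorithm of [5] balances randomly ordered tokens using knowledge of the whole graph. Local load balancing on changing graphs, analyzed by potential functions, goes back to Aiello et al. [9] and Awerbuch and Leighton [10]. Our rule for selecting edges is a variant of the max-neighbor rule of Dinitz et al. [11].

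## 2 Notation and Assumptions

### 2.1 Network and Adversary

The node set $\mathcal V$ has size $n\ge2$. In round $q$ the network is a connected undirected graph $\mathcal G^q$ on $\mathcal V$. The sequence $(\mathcal G^q)_{q\ge0}$ is arbitrary, unknown to the nodes, and independent of their random choices.

Nodes have distinct $O(\log n)$-bit identifiers and private randomness. They start together and know $n$ and $k\le n$.

### 2.2 Communication

As in the Sym-Diff and Rand-Diff protocols [4, 5], neighbors may exchange control information within a round. We use three exchanges per round. In each exchange a node broadcasts $O(\log n)$ bits to its neighbors. It attaches a token to at most one of the three broadcasts.

Every node keeps all tokens it has seen. We write $K_v$ for this set and call $v$ a *holder* of each token in $K_v$.

### 2.3 Parameters

Throughout,
$$
\lambda=\lceil\ln n\rceil,\qquad N=512k\lambda,\qquad b=\lceil 8N^{2/3}\rceil .
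$$
In particular, $N\ge512$ and $b\ge512$. We have not optimized the constants.

## 3 Spreading the Tokens of One Node

We first design a procedure that copies the tokens of one source to $H$ nodes. It is built in three steps.

### 3.1 Reformulation via Sampling

A *slot* consists of a unique tag and a token. The tag is the identifier of the slot's creator together with the round of creation.

A *full* node has a pool of tokens and can create a *fresh* slot, whose token it draws uniformly from the pool. Initially only the source is full, and its pool $B$ is the set of tokens it holds.

Every other node $v$ collects slots in a *record* $J_v$. To *record* a set of slots, $v$ adds those not yet in $J_v$ in order of their tags, and stops if $|J_v|$ reaches $N$. At that moment $v$ becomes full, and its pool is the set of tokens appearing in $J_v$.

With high probability, $N$ independent samples contain all of $B$. All full nodes then have the same pool. It therefore suffices to deliver many distinct slots, and it does not matter which slots a node receives.

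### 3.2 Compressed Gossip with Memory

Since slots are interchangeable, we can treat them as a scalar load. Each non-full node keeps a *buffer* of slots. Its *height* $\ell_v$ is the size of the buffer. A full node has height $b$.

**One gossip round.** Ties are broken by identifier.

1. Every node broadcasts its height.
2. Every node $u$ finds a neighbor $v$ of least height. If $\ell_u-\ell_v\ge2$, then $u$ offers $v$ a slot. The slot is fresh if $u$ is full, and is otherwise the buffered slot with the largest tag.
3. Every node that received offers accepts the one from the highest sender and announces its choice. The accepted slot moves to its buffer and leaves the sender's buffer.

Exact gossip would send an amount proportional to $\ell_u-\ell_v$ along every edge. This round compresses that flow to at most one outgoing and one incoming unit per node. Whatever is not sent stays in the buffer for later graphs, as it does in the error-feedback memory of ADOM+.

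The next lemma resembles the contraction assumption on gossip matrices in [2]. Let $d_v=b-\ell_v$, and let $I$ be the total number of buffered slots.

**Lemma 1.** *Suppose that some node is full, at least $b$ nodes are not full, and $I<b^2/16$. Then one gossip round on any connected graph gives*
$$
\|d^{\,\mathrm{new}}\|^2\le\|d\|^2-b .
$$

As a consequence, $b^2$ gossip rounds place $\Omega(b^2)$ distinct slots in buffers of size less than $b$.

### 3.3 Algorithm Design and Convergence

After the gossip rounds, non-full nodes broadcast random slots from their records. A record has fewer than $N$ slots, so $\Omega(b^2)$ slots produce new copies at total rate $\Omega(b^2/N)$. To stop this, the adversary must let many of them spread widely, or let $\Omega(b)$ nodes become full.

Thus $O(b^2)$ rounds make progress of order $\min\{b^4/N,\,Nb\}$. The two terms balance at $b\asymp N^{2/3}$.

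---

**Algorithm 1: Spread$(H)$**, for $b\le H\le n-b$

1. All records are emptied and no node is full. Each node with $K_v\ne\emptyset$ *volunteers* independently with probability $1/n$. A volunteer becomes full, with its current $K_v$ as pool.
2. Repeat the following *phase* $\lceil640H/b\rceil$ times.
   - **Gossip stage.** Empty all buffers and perform $b^2$ gossip rounds. Then each non-full node records its buffer.
   - **Copy stage.** Perform $b^2$ rounds of the following. Each full node broadcasts a fresh slot. Each non-full node with a nonempty record broadcasts a uniformly random slot from it. Each non-full node records the slots it hears.

---

The procedure is well defined for any number of volunteers. We need a guarantee only when there is exactly one.

**Theorem 1.** *Algorithm 1 takes $O(Hb)$ rounds. Condition on there being exactly one volunteer, and fix a token $x$ that it holds at the start. With probability at least $1/2$, the token $x$ has at least $H$ holders at the end.*

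## 4 Dissemination from an Arbit Placement

### 4.1 Doubling Procedure

Suppose every token has $h$ holders. Among $O((n/h)\log n)$ random volunteers, every token is likely to be held by many. Running Spread$(2h)$ for each volunteer doubles the number of holders at a cost of $O(nb\log n)$ rounds, independently of $h$.

To start and finish we use a procedure **Mix**. It lasts $2k(b+16\lambda)$ rounds, in each of which every node with $K_v\neq\emptyset$ broadcasts a uniformly random token from $K_v$.

---

**Algorithm 2**

1. Run Mix and set $h=b$.
2. While $h<n-b$: set $H=\min\{2h,n-b\}$, run Spread$(H)$ a total of $\lceil24\lambda n/h\rceil$ times, and set $h=H$.
3. Run Mix.

---

The schedule depends only on $n$ and $k$, so every node can follow it locally.

### 4.2 Main Theorem

**Theorem 2.** *For every oblivious sequence of connected graphs and every initial placement of $k\le n$ tokens, Algorithm 2 terminates in*
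$$
O\big(nk^{2/3}\log^{8/3}n\big)
$$
*rounds. With probability at least $1-n^{-2}$, every node then holds every token.*

In particular, if each node has an input of $O(\log n)$ bits, then all nodes can compute any function of the inputs in $\tilde O(n^{5/3})$ rounds with messages of $O(\log n)$ bits.

### 4.3 Comparison with Augustine et al. [5]

Theorem 2 matches the exponent that [5] obtains for Rand-Diff on paths-respecting sequences, and it holds for all connected sequences. It does not reach their centralized bound $\tilde O(n^{3/2})$, and we do not claim that $5/3$ is optimal.

Two extensions remain open. The first is to adaptive adversaries, since our proof needs the movement of slots to be independent of their tokens. The second is to the model of [1] with a single broadcast per graph, since our gossip round needs a handshake to move a slot without duplicating it.

# Appendix

We use two standard facts [12].

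**Chernoff bound.** Consider $T$ trials, each of which succeeds with probability at least $p$ conditionally on the past. The probability of fewer than $pT/2$ successes is at most $e^{-pT/8}$.

**Efron–Stein inequality.** Let $Y$ be a function of independent random variables, and let $Y_j$ be any function of all but the $j$-th of them. Then $\operatorname{Var}Y\le\sum_j\mathbb E(Y-Y_j)^2$.

## A Proof of Lemma 1

A node accepts at most one slot per round, and only when its height is at most $b-2$. So buffers have size at most $b-1$, and full nodes accept nothing.

Write $u\to v$ for an accepted offer. Let $o_v,i_v\in\{0,1\}$ count the slots that $v$ sends and accepts. If $v$ is not full, then $d_v^{\,\mathrm{new}}=d_v+o_v-i_v$, and hence
$$
(d_v^{\,\mathrm{new}})^2-d_v^2\le2d_v(o_v-i_v)+o_v+i_v .
$$
This also holds for full nodes, where $d_v=d_v^{\,\mathrm{new}}=0$. Summing over all nodes gives
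$$
\|d^{\,\mathrm{new}}\|^2-\|d\|^2\le-2\sum_{u\to v}(\ell_u-\ell_v-1).\tag{1}
$$

Call an integer $y$ *vacant* if $\min_v\ell_v<y<b$ and no node has height $y$. For a vacant $y$, some node lies below $y$ and a full node lies above it. By connectivity, there is an edge $\{u,v\}$ with $\ell_u>y>\ell_v$.

The node $u$ therefore makes an offer to some $v'$ with $\ell_{v'}\le\ell_v$. The node $v'$ accepts an offer from some $u'$ with $\ell_{u'}\ge\ell_u$. Thus $y$ lies strictly between the heights of the endpoints of an accepted offer. Since $\ell_u-\ell_v-1$ counts the integers strictly between $\ell_v$ and $\ell_u$, the sum in (1) is at least the number of vacant integers.

There are at least $b$ non-full nodes, so $\min_v\ell_v\le I/b<b/16$. If the non-full nodes have $r$ distinct positive heights, then $r(r+1)/2\le I$, so $r<b/\sqrt8$. The number of vacant integers is therefore at least
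$$
b-1-\frac b{16}-\frac b{\sqrt8}\ge\frac b2 .
$$
Substituting this into (1) proves the lemma. ∎

## B Proof of Theorem 1

There are $\lceil640H/b\rceil$ phases of $2b^2$ rounds each. Since $H\ge b$, the total is $O(Hb)$.

Condition on the state before the call and on the unique volunteer. Let $B$ be its pool, so that $x\in B$ and $|B|\le k$. Let $F$ be the current set of full nodes. For a slot $j$, put
$$
V(j)=\{v:\ j\in J_v\}.
$$
The sets $F$ and $V(j)$ only grow, and every node belongs to at most $N$ of the sets $V(j)$. We use the Lyapunov function
$$
\Phi=N|F|+\sum_j\min\{|V(j)|,H\},
$$
which never decreases.

**Lemma 2.** *If $|F|<H$ at the start of a phase, then at the end of its gossip rounds the buffers contain at least $b^2/16$ distinct slots, all created in this phase.*

*Proof.* The set $F$ is constant during the gossip rounds, and its complement has more than $n-H\ge b$ nodes. Slots are moved between buffers but are never duplicated or deleted. So the buffered slots are distinct, and $I$ is nondecreasing.

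Suppose that $I<b^2/16$ at the end. Then Lemma 1 applies in all $b^2$ rounds, and $\|d\|^2$ falls by at least $b^3$. But the buffers start empty, so the total decrease equals
$$
\sum_{v\notin F}\big(b^2-(b-\ell_v)^2\big)\le2bI<b^3/8 .
$$
This is a contradiction. ∎

**Lemma 3.** *Condition on any history in which $|F|<H$ at the start of a phase. With probability at least $1-e^{-b^2/16}$, the phase increases $\Phi$ by at least $Nb/64$.*

*Proof.* Consider the slots given by Lemma 2. The *home* of such a slot is the node whose buffer contains it when the gossip rounds end. No home was full at the start of the phase, and each node is the home of fewer than $b$ slots.

During the copy stage, call such a slot $j$ *live* if its home is not full and $|V(j)|<H$. A home that is not full has recorded its entire buffer. Hence the home of a live slot $j$ belongs to $V(j)$.

*Few live slots.* Suppose that at some time fewer than $b^2/32$ slots are live. Then at least $b^2/32$ are not live, and one of the following holds.

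- At least $b^2/64$ slots have full homes. Then at least $b/64$ nodes became full in this phase, and $\Phi$ has grown by at least $Nb/64$.
- At least $b^2/64$ slots have $|V(j)|\ge H$. These slots were created in this phase, so $\Phi$ has grown by at least $b^2H/64$. This is at least $Nb/64$, because $bH\ge b^2\ge N$.

*Many live slots.* Now consider a copy round that starts with at least $b^2/32$ live slots. Put $\sigma=N^{1/3}/2$, so that $4\le\sigma\le\min\{N,H\}$ and
$$
\frac{b^2}{64N}\ge2\sigma .
$$
We claim that, conditionally on the past, the round increases $\Phi$ by at least $\sigma$ with probability at least $1/2$.

If a node becomes full in this round, then $\Phi$ grows by at least $N\ge\sigma$. If no node becomes full, then every non-full node records all the slots it hears. So it suffices to show that, with probability at least $1/2$, recording all the slots heard would add at least $\sigma$ to $\Phi$.

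For a live slot $j$, let $C(j)$ be the component containing its home in the subgraph of the current graph induced by $\mathcal V\setminus F$. Call $j$ *closed* if $C(j)\subseteq V(j)$, and *open* otherwise. At least $b^2/64$ live slots are of the same type.

*Case 1: at least $b^2/64$ slots are open.* For each open $j$, choose an edge $\{u_j,v_j\}$ inside $C(j)$ with $u_j\in V(j)$ and $v_j\notin V(j)$. Let $X$ be the number of open slots $j$ that are broadcast by their node $u_j$.

Each node chooses one slot, independently of the other nodes. So $X$ is a sum of independent indicators, one per node. Each $u_j$ is not full and so has fewer than $N$ recorded slots, which gives
$$
\mathbb EX\ge\frac{b^2}{64N}\ge2\sigma\ge8 .
$$
By Chebyshev's inequality, $\Pr[X<\mathbb EX/2]\le4/\mathbb EX\le1/2$. Each of the $X$ slots has $|V(j)|<H$ and reaches a node outside $V(j)$. So each contributes at least one to the increase of $\Phi$.

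*Case 2: at least $b^2/64$ slots are closed.* Every node of a component has recorded all the closed slots of that component. Hence a component has fewer than $N$ closed slots, and there are at least $b^2/(64N)\ge2\sigma$ components.

The graph is connected and $F\ne\emptyset$, so every component contains a node adjacent to a full node. That node hears a fresh slot. If the fresh slots of this round reach $r_1,r_2,\dots$ non-full nodes respectively, their contribution is
$$
\sum_i\min\{r_i,H\}\ge\min\Big\{\sum_ir_i,\ H\Big\}\ge\sigma .
$$
This proves the claim.

*Conclusion.* Call a copy round *good* if it starts with fewer than $b^2/32$ live slots or increases $\Phi$ by at least $\sigma$. Each round is good with conditional probability at least $1/2$. By the Chernoff bound, at least $b^2/4$ rounds are good, except with probability $e^{-b^2/16}$.

If some round starts with few live slots, the first part of the proof gives the required increase. Otherwise $\Phi$ grows by at least $\sigma b^2/4\ge Nb$. ∎

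**Lemma 4.** *Let $(V_j)$ be a finite family of subsets of $\mathcal V$ such that each node lies in at most $N$ of them and*
$$
\sum_j\min\{|V_j|,H\}\ge9HN .
$$
*Select each index independently with probability $p\ge1/k$. The union of the selected sets has at least $H$ elements with probability at least $5/6$.*

*Proof.* Shrink each $V_j$ to size $\min\{|V_j|,H\}$, and let $Y$ be the size of the union of the selected sets. By concavity, a node that lies in $t\le N$ sets is covered with probability
$$
1-(1-p)^t\ge\frac tN\big(1-(1-p)^N\big)\ge\frac{8t}{9N}.
$$
Summing over the nodes gives $\mathbb EY\ge8H$.

Let $Y_j$ be the size of the union when index $j$ is omitted. Then $0\le Y-Y_j\le H$. Moreover, $\sum_j(Y-Y_j)$ counts the nodes covered exactly once, so it is at most $Y$. The Efron–Stein inequality gives $\operatorname{Var}Y\le H\,\mathbb EY$. Therefore
$$
\Pr[Y<H]\le\frac{H\,\mathbb EY}{(\mathbb EY-H)^2}\le\frac8{49}<\frac16 .\qquad∎
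$$

**Proof of Theorem 1.** Call the complete history of tags in buffers, broadcasts and records the *skeleton* of the execution. No rule governing tags depends on the token in a slot. So the skeleton is a function of the graph sequence, the volunteer, and the coins used to choose slots from records.

There are at most $3n$ phases, and $b^2/16\ge4N$. By Lemma 3 and a union bound, except with probability $3ne^{-4N}\le1/8$, the final skeleton satisfies $|F|\ge H$ or $\Phi\ge10HN$. In that event,
$$
|F|\ge H\qquad\text{or}\qquad\sum_j\min\{|V(j)|,H\}\ge9HN.\tag{2}
$$

Fix an ordering of the tokens. Give every possible tag $j$ an independent variable $\omega_j$, uniform on $(0,1]$. We realize the algorithm by letting a creator with pool $P$ put the $\lceil\omega_j|P|\rceil$-th element of $P$ into slot $j$. Define the *ideal token* of $j$ as the $\lceil\omega_j|B|\rceil$-th element of $B$.

The graph sequence is oblivious, so the variables $\omega_j$ are independent of the skeleton. Conditionally on the skeleton, the ideal tokens are therefore independent and uniform on $B$.

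Let $E$ be the event that, for every full node other than the volunteer, the ideal tokens of its $N$ recorded slots include all of $B$. Then
$$
\Pr[E^c\mid\text{skeleton}]\le nk\,e^{-N/k}\le1/8 .
$$

On $E$, every slot carries its ideal token and every full node has pool $B$. This follows by induction on time. A creator with pool $B$ produces ideal tokens. A node whose $N$ recorded slots carry ideal tokens obtains pool $B$, by the definition of $E$.

Now condition on a skeleton satisfying (2).

- If $|F|\ge H$, then on $E$ all full nodes hold $x$.
- Otherwise, apply Lemma 4 to the sets $V(j)$, selecting the slots whose ideal token is $x$. Here $p=1/|B|\ge1/k$. With probability at least $5/6$, these slots are recorded by at least $H$ nodes in total. On $E$, all those nodes hold $x$.

The total failure probability is at most $1/8+1/8+1/6<1/2$. ∎

## C Proof of Theorem 2

**Lemma 5.** *If a token has $h\ge1$ holders when Mix starts, it has at least $\min\{n,h+b\}$ holders afterwards, except with probability $n^{-4}$.*

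*Proof.* As long as some node lacks the token, connectivity gives an edge from a holder to a non-holder. That holder broadcasts the token with probability at least $1/k$. Count a round as a success if the token gains a holder or is already held by all nodes. By the Chernoff bound, there are at least $b+16\lambda$ successes, except with probability $e^{-(b+16\lambda)/4}\le n^{-4}$. ∎

**Correctness.** Fix a token $x$. By Lemma 5, after the first Mix it has at least $\min\{n,b\}$ holders, except with probability $n^{-4}$.

Consider an iteration of the while loop at whose start $x$ has at least $h$ holders. Its parameter satisfies $b\le H\le n-b$. In each call to Spread, the probability that there is exactly one volunteer and that it holds $x$ is at least
$$
\frac hn\Big(1-\frac1n\Big)^{n-1}\ge\frac h{en}.
$$
By Theorem 1, conditionally on the past, each call leaves $x$ with at least $H$ holders with probability at least $h/(6n)$. No call ever removes a holder. So the iteration fails to produce $H$ holders with probability at most
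$$
\Big(1-\frac h{6n}\Big)^{24\lambda n/h}\le n^{-4}.
$$

If no failure has occurred, $x$ has at least $n-b$ holders when the loop ends. This also holds when the loop is skipped, since then $n\le2b$. By Lemma 5, the last Mix delivers $x$ to all nodes, except with probability $n^{-4}$.

The two calls to Mix and the loop iterations number at most $n$ in total. A union bound over them and over the $k\le n$ tokens bounds the failure probability by $n^{-2}$.

**Complexity.** The two calls to Mix take $O(k(b+\log n))$ rounds. One loop iteration takes
$$
O\Big(\frac{n\log n}{h}\Big)\cdot O(Hb)=O(nb\log n)
$$
rounds, because $H\le2h$. There are $O(\log n)$ iterations, and $b=O((k\log n)^{2/3})$. The total is $O(nk^{2/3}\log^{8/3}n)$.

Heights and round numbers are bounded by a polynomial in $n$. Hence all tags and control messages have $O(\log n)$ bits. ∎
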